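# DIFFERENTIAL EQUATIONS DRIVEN BY THE SOLUTION TO A STOCHASTIC HEAT EQUATION

Claude

*Autonomous unpublished manuscript*

At a fixed point in space, the solution to the stochastic heat equation is as rough as fractional Brownian motion of Hurst index $1/4$, where the canonical rough path ceases to exist. We show that noncommutative linear differential equations driven by this process nevertheless have strong solutions, provided the spatial point is kept as a variable. After a logarithmic multiple of the sum of squared commutators is subtracted from the equation, its polygonal approximations converge in $L^2$, as distributions in space, up to an explicit and sharp critical time. The limit is a local flow and a matrix-valued multiplicative chaos. For isotropic rotations we also identify the behavior after the critical time: the rescaled solution converges to a white noise independent of the driving field.

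**1. Introduction.** Let $u=(u^1,\dots,u^d)$, $d\ge2$, where the $u^i$ are independent solutions of $\partial_tu=\frac12\partial_x^2u+\dot W$ on $[0,\infty)\times\mathbb R$, started from zero and driven by space-time white noise. Swanson [18] proved that $t\mapsto u^i(t,x)$ has a nontrivial quartic variation, and proposed to build a calculus for it from Riemann sums. He found that alternating sums of its squared increments converge to an independent Brownian motion. The resulting change-of-variable formula in law was proved by Burdzy and Swanson [2]. Versions for the fractional Brownian motion $B^{1/4}$ are due to Nourdin and Réveillac [16] and, in the plane, to Nourdin [15].

These formulas integrate gradients. A calculus should also solve differential equations, beginning with

$$dX=X\sum_iA_i\,du^i(t,x),\tag{1.1}$$

where $A_1,\dots,A_d$ are complex $M\times M$ matrices. Unless the matrices commute, (1.1) involves the Lévy areas of the path, and here there is a well-known obstruction. Coutin and Qian [7] showed that the areas of polygonal approximations to $B^H$ diverge for $H\le1/4$. Rough paths above $B^{1/4}$ exist [17, 19], but their values on an interval depend on the path outside it. Chevyrev and Ferrucci [6] proved that this is unavoidable for square-integrable lifts; see also Han [11]. Hairer [10] obtained a limit in law by multiplying the noise by a vanishing factor. The original noise then disappears, and only independent Brownian motions acting along Lie brackets remain. Hairer's rough path above $u$ in [9] runs in the space variable and does not bear on (1.1).

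Here we keep the noise at full strength and use the fact that $x$ can vary. Let $u_n(\cdot,x)$ be the polygon through the values of $u(\cdot,x)$ at the times $j/n$. Put

$$B_{ij}=[A_i,A_j],\qquad L=\sum_{i<j}B_{ij}^2,\qquad \mathcal B=\sum_{i<j}B_{ij}\otimes\overline{B_{ij}},\qquad T=\frac{2\pi}{\rho}\in(0,\infty],$$

where $\rho$ is the spectral radius of $\mathcal B$. Let $X_n(s,t,x)$ solve the ordinary differential equation

$$dX_n=X_n\Big(\sum_iA_i\,du_n^i(t,x)-\frac{\log n}{8\pi}L\,dt\Big),\qquad X_n(s,s,x)=1,\tag{1.2}$$

and write $X_n(s,t,\varphi)=\int\varphi(x)X_n(s,t,x)\,dx$.

Our main result, Theorem 3.4, holds for arbitrary matrices. It says that

$$X(s,t,\varphi)=\lim_{n\to\infty}X_n(s,t,\varphi)\quad\text{exists in }L^2\text{ when }t-s<T.$$

The limit depends only on the increments of $u$ in $[s,t]\times\operatorname{supp}\varphi$, and it satisfies a flow identity. The time $T$ is sharp: for $t>T$, the second moment of $X_n(0,t,\varphi)$ grows like $n^{(t/T-1)/2+o(1)}$. There is no conflict with [6, 11], since $X$ is constructed as a distribution in $x$ and not at individual points. To our knowledge, this is the first local solution theory for noncommutative equations at the index $1/4$.

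In Section 4 we deduce that all renormalized iterated integrals of $u$ exist for all times. We also determine both phases for rotations. For example, let $A_1,A_2,A_3$ be the standard generators of $SO(3)$, and let $g_n$ solve (1.2) with $s=0$ and no counterterm. Then

$$n^{t/4\pi}g_n(t,\cdot)\to X(0,t,\cdot)\quad(t<\pi),\qquad\qquad n^{1/4}g_n(t,\cdot)\Rightarrow\text{white noise}\quad(t>\pi).$$

The first limit is a function of $u$, and the second is independent of $u$. Thus an independent noise, as in [18], does appear, but only after a deterministic time.

The constants have a simple explanation. Each area of $u_n$ resembles a Brownian motion of variance $(\log n)/4\pi$ per unit time, and the last term in (1.2) is its Itô correction. The areas at $x$ and $y$ have covariance about $(2\pi)^{-1}\log(1/|x-y|)$ per unit time. Hence (1.2) exponentiates a field that is log-correlated in $x$.

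The resulting picture parallels scalar imaginary chaos [12, 13], and Section 4.2 adapts the electrostatic inequality and nearest-neighbor integration used in [12]. Matrix-valued chaos measures have been built from other fields, in the $L^2$ phase, by Chevillard, Rhodes and Vargas [5] and by Baverez [1].

The difficulty is that the areas are not Brownian motions and are coupled to the path. Also, the moments of $X_n$ grow like powers of $n$, which can overwhelm polynomially small errors. We therefore condition on $u$ along two time grids, refining the block decomposition in [18, Lemma 3.6]. Blocks of length $(\log n)^{-5/4}$ give exact growth exponents, and blocks of length $n^{-1/8}$ give polynomial rates of convergence.

We do not treat nonlinear vector fields, other approximation schemes, or the time $t=T$. Outside the setting of Section 4.2, weaker forms of convergence may persist beyond $T$.

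**2. The Lévy area of $u$.** We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$, and $O_q(\varepsilon)$ for a random variable whose $L^q$ norm is at most $C_q\varepsilon$ for every finite $q$. The total variation of a path $z$ on $I$ is $[z]_I$. Its polygonal interpolation at the times $j/n$ is $z_n$; in auxiliary statements, $n$ need not be an integer. Constants may depend on the matrices and on bounded ranges of time and space.

Divide $[0,\infty)$ into intervals of length at most one, called *blocks*. Let $\mathcal G$ be generated by the profiles $u(s,\cdot)$ at their endpoints, and put

$$m=E[u\mid\mathcal G],\qquad b=u-m.$$

On a block $I=[s,s+\delta]$, the field $u$ is the heat flow of $u(s,\cdot)$ plus a fresh solution built from the noise in $I$. Let $\zeta$ be the final profile of this fresh solution. The spatial Fourier mode $\xi$ is an Ornstein–Uhlenbeck process of rate $\lambda=\xi^2/2$, so

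$$\hat m(s+\tau)=e^{-\lambda\tau}\hat u(s)+\frac{\sinh\lambda\tau}{\sinh\lambda\delta}\,\hat\zeta.\tag{2.1}$$

The restrictions of $b$ to the blocks, called *bridges*, are independent of each other and of $\mathcal G$. In the time variable $\tau$, each component of a bridge has covariance

$$\frac1{2\pi}\int e^{i\xi(x-y)}\,\frac{\sinh\lambda\tau\,\sinh\lambda(\delta-\tau')}{\lambda\sinh\lambda\delta}\,d\xi,\qquad \tau\le\tau'.\tag{2.2}$$

The fraction is the Dirichlet Green function of $\lambda^2-\partial_\tau^2$. In particular, a bridge is obtained from one of unit length by the scaling $\delta^{1/4}b(\tau/\delta,x/\sqrt\delta)$.

LEMMA 2.1. *Let $I$ be a block of length $\delta$ whose endpoints are multiples of $1/n$. Then $[m(\cdot,x)]_I=O_q(\delta^{1/4})$, and*

$$[m_n(\cdot,x)-m(\cdot,y)]_I+|b_n(\tau,x)-b(\tau,y)|=O_q(n^{-1/4}+|x-y|^{1/2}),\tag{2.3}$$

$$|Eb^i(\tau,x)b^i(\tau',y)|\le C_j(\delta/|x-y|^2)^j\qquad\text{for every }j\ge1.\tag{2.4}$$

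*If all blocks have length $\delta$, then for any $k$ of them and any $\theta>0$,*

$$E\exp\Big(\theta\sum_I[m(\cdot,x)]_I\Big)\le\exp(C_\theta k\delta^{1/4}).\tag{2.5}$$

PROOF. Let $e=\tau\wedge(\delta-\tau)$. The spectral densities of $u(s,\cdot)$ and $\zeta$ are at most $C/\lambda$ and $C/(\lambda+\delta^{-1})$. Differentiating (2.1) gives

$$\|\partial_\tau m\|_2\le Ce^{-3/4},\qquad\|\partial_\tau^2m\|_2\le Ce^{-7/4},\qquad\|\partial_x\partial_\tau m\|_2\le Ce^{-5/4}.\tag{2.6}$$

Integration gives the first claim. The variation in (2.3) has $L^q$ norm at most

$$C\int_0^\delta\big(e^{-3/4}\wedge n^{-1}e^{-7/4}+e^{-3/4}\wedge|x-y|e^{-5/4}\big)\,d\tau,$$

which has the stated order. The bound for $b$ holds because its increments have no larger variance than those of $u$.

For $\delta=1$, the $j$th derivative in $\lambda$ of the fraction in (2.2) is $O((1+\lambda)^{-1-j})$, uniformly in $\tau,\tau'$. Integration by parts in $\xi$ and scaling prove (2.4).

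For (2.5), split $\partial_\tau m$ on $I$ into the contributions of the noise $l$ blocks earlier, $l\ge0$. For $l\ge1$, the variance of this contribution is $C\int_{(l-1)\delta}^{l\delta}(\tau+v)^{-5/2}dv$. Hence, for all $l\geq0$, its standard deviation is at most $Cp_le^{-3/4}$, where $p_l=c(1+l)^{-5/4}$ and $\sum p_l=1$. Let $Z_{I,l}$ be the integral over $I$ of its absolute value. Jensen's inequality gives $E\exp(\theta Z_{I,l}/p_l)\le\exp(C_\theta\delta^{1/4})$. For fixed $l$, these variables are independent as $I$ varies. Hölder's inequality in $l$, with weights $p_l$, finishes the proof. $\square$

Suppose $n\delta$ and $n'\delta$ are integers. For a bridge of length $\delta$, let $K_{n,n'}(\delta,r)$ be the covariance of $\int b_n^1\,db_n^2$ at $x=0$ and $\int b_{n'}^1\,db_{n'}^2$ at $x=r$. Write $K_n=K_{n,n}$, and put

$$\Phi(y)=e^{-|y|}(\cos y+\sin|y|),\qquad F(\omega,y)=\frac1{2\pi}\int\frac{e^{i\xi y}\,d\xi}{\omega^2+\xi^4/4}=\frac{\Phi(y|\omega|^{1/2})}{2|\omega|^{3/2}},$$

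$$f(\theta,y)=\Big(\sin\theta\sum_{l\in\mathbb Z}F(\theta+2\pi l,y)\Big)^2,\qquad\psi(y)=\frac1\pi\int_0^\pi\big(f(\theta,0)-f(\theta,y)\big)\,d\theta\ge0.$$

LEMMA 2.2. *We have $\psi(y)=(2\pi)^{-1}\log(1+|y|)+O(1)$. There is a constant $c_0$ such that, for $r^2\le\delta$,*

$$K_n(\delta,r)=\delta\Big(\frac{\log n\delta}{4\pi}+c_0-\psi(r\sqrt n)\Big)+O\big(\delta^{3/4}(n^{-1/4}+|r|^{1/2})\big).\tag{2.7}$$

*For all $r$ and $j\ge1$,*

$$K_n(\delta,r)=\frac\delta{4\pi}\log_+\!\big(\delta(n\wedge r^{-2})\big)+O(\delta),\tag{2.8}$$

$$|K_{n,n'}(\delta,r)|\le C_j\,nn'(\delta/r^2)^j.\tag{2.9}$$

*If $n'/n$ is an integer and $r^2n'\ge1$, then*

$$|K_{n,n'}(\delta,r)|\le C\delta\big(1+\log_+(\delta/r^2)\big).\tag{2.10}$$

PROOF. By Wick's formula, $K_{n,n'}$ is a sum of $O(nn'\delta^2)$ products of two covariances. So (2.9) follows from (2.4). For the remaining claims we may take $\delta=1$, by scaling.

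Replace the Dirichlet Green function in (2.2) by the periodic one, and discard the constant mode. This gives a field with independent components of the form

$$\tilde b(\tau,x)=\sum_{l\ne0}\beta_l(x)e^{2\pi il\tau},\qquad E\beta_l(0)\overline{\beta_{l'}(r)}=\mathbf 1_{l=l'}F(2\pi l,r).$$

Comparing the two Green functions shows that $\tilde b$ has the same time increments in law as $b+v$, where $v$ is independent of $b$ and

$$\hat v(\tau)=\hat\zeta_0\Big(\frac{\cosh\lambda(\tau-1/2)}{\cosh(\lambda/2)}-1\Big).$$

Here $\zeta_0$ has spectral density proportional to $\lambda^{-1}\coth(\lambda/2)$. The field $v$ satisfies (2.6), and hence the variation bounds in Lemma 2.1.

The area of $b_n+v_n$ exceeds that of $b_n$ by

$$\varrho_n(x)=\int b_n^1\,dv_n^2-\int b_n^2\,dv_n^1+\int v_n^1\,dv_n^2.$$

This variable is orthogonal to the areas of the bridge. It is bounded in $L^2$, and by (2.3) it lies within $C(n^{-1/4}+|x|^{1/2})$ of a fixed variable $\varrho_\infty(0)$. It therefore suffices to prove the estimates for the area covariance $\tilde K$ of $\tilde b$.

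The area of a closed polygon with vertices $z_j$ is $\frac12\sum_jz_j^1(z_{j+1}^2-z_{j-1}^2)$. Consequently,

$$\tilde K_{n,n'}(r)=\sum_{l,l'\ne0}w_nw_{n'}F(2\pi l,r)F(2\pi l',r),\qquad w_n=n\sin(2\pi l'/n)\mathbf 1_{n\mid l+l'}.\tag{2.11}$$

Since $|w_n|\le2\pi(|l|\wedge|l'|)$, the sum is at most $C\sum_{n'\mid l+l'}h_lh_{l'}$, where $h_l=|l|^{-1/2}e^{-|r|\sqrt{|l|}}$. By Cauchy–Schwarz, the terms with $l+l'=jn'$ contribute at most $Ce^{-|r|\sqrt{|j|n'}/2}(1+\log_+r^{-2})$. Summing over $j$ proves (2.10).

For $n=n'$, group the terms of (2.11) modulo $n$. With $y=r\sqrt n$, we obtain

$$\tilde K_n(r)=\frac2n\sum_{1\le j\le n/2}f(2\pi j/n,y).$$

On $(0,\pi]$ we have $f(\theta,y)=\Phi(y\sqrt\theta)^2/(4\theta)+f_1(\theta,y)$, where $|f_1|\le C$ and $|\partial_\theta f_1|\le C\theta^{-1/2}$, uniformly in $y$. Thus

$$\tilde K_n(r)=\frac1{4\pi}\sum_{1\le j\le n/2}\frac{\Phi(r\sqrt{2\pi j})^2}j+\frac1\pi\int_0^\pi f_1(\theta,y)\,d\theta+O(1/n).$$

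Now $\Phi(y)=1+O(y^2)$ at zero, and $\Phi$ decays exponentially. This gives (2.8), the estimate for $\psi$, and (2.7) at $r=0$.

Finally, $v\mapsto(1-\Phi(r\sqrt{2\pi v})^2)/v$ has total variation $O(r^2)$ on $(0,\infty)$. Replacing its sum by an integral gives $\tilde K_n(0)-\tilde K_n(r)=\psi(y)+O(r^2+1/n)$, which proves (2.7). $\square$

The increments of a bridge satisfy the following substitute for independence.

LEMMA 2.3. *Let $\{J\}$ be intervals in a block with disjoint interiors and with endpoints on the grid of mesh $1/n$. Let $Z_J\in L^2$ be a function of the increments of $b_n(\cdot,x)$ in $J$. Then*

$$E\prod_J|Z_J|\le\prod_J\|Z_J\|_2,\qquad\operatorname{Var}\sum_JZ_J\le2\sum_J\operatorname{Var}Z_J.$$

PROOF. Expand (2.2) in sine functions. For a step function $h$, this gives

$$\operatorname{Var}\int h\,db^i=\frac1{4\pi}\int d\xi\iint(h(\tau)-h(\tau'))^2\,\lambda^2\Gamma_\lambda(\tau,\tau')\,d\tau\,d\tau',$$

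where $\Gamma_\lambda\ge0$ is the Neumann Green function of $\lambda^2-\partial_\tau^2$. Suppose $h=\sum h_J$, with $h_J$ supported in $J$. For almost every $(\tau,\tau')$, at most two of the differences $h_J(\tau)-h_J(\tau')$ are nonzero. So the joint covariance matrix of the increments is at most twice its block diagonal part.

Under exactly this condition, Chen, Dafnis and Paouris [4, Theorem 1(i)] prove the first inequality for centered Gaussian vectors. For the second, apply the first to $e^{\theta Z_J}$ with $Z_J$ bounded, expand to second order at $\theta=0$, and remove the truncation. $\square$

For a path $z$ of bounded variation, let $S_k(z;J)$ be its $k$-fold iterated integral over $J$. Let $\ell_k(z;J)$ be the term of degree $k$ in $\log\sum_jS_j$. Let $V(z;J)$ be the $p$-variation of $(S_1,\dots,S_4)$ in the Carnot–Carathéodory metric, with $p=9/2$. We use the translation estimate [8, Section 9.4] and Lyons' extension theorem [14, Theorem 2.2.1]:

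$$V(z+z';J)\le C\big(V(z;J)+[z']_J\big),\qquad|S_k(z;J)|\le\frac{(CV(z;J))^k}{\Gamma(1+k/p)}\quad(k\ge1).\tag{2.12}$$

Part (b) below serves the same purpose as the greedy partitions in [3].

LEMMA 2.4. *Let $n\ge3$ and $\Lambda=\log n$. Let $I$ be a block with endpoints on the grid, and abbreviate $V(J)=V(b_n(\cdot,x);J)$, and likewise $\ell_k(J)$.*

*(a) For $J\subset I$, we have $E\ell_k(J)=0$ for $k\le4$, and $\|V(J)\|_q\le C\sqrt q\,(\Lambda|J|)^{1/4}$.*

*(b) If $\Lambda|I|\le1$, then $I$ can be cut into $\mathcal N$ intervals on which $V\le1$, where $Ee^{\theta\mathcal N}\le C_\theta$ for all $\theta$.*

PROOF. The tensor $E\ell_k(J)$ is invariant under orthogonal transformations of $\mathbb R^d$. It therefore vanishes for odd $k$. For $k=2,4$, it is a combination of pairings, which are unchanged when words are reversed. A Lie element of even degree changes sign under reversal, so the tensor vanishes in these cases too.

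We next show that

$$\|\ell_k(J)\|_2\le C(\Lambda|J|)^{k/4},\qquad k\le4.\tag{2.13}$$

This is clear for $k=1$. By the Campbell–Baker–Hausdorff formula, and equivalence of moments in a fixed Wiener chaos, it suffices to treat intervals with endpoints on the grid.

For $k=2$, refine the partition at the endpoints of $J$. On $J$, the field $b$ is a new bridge plus the difference of the two conditional means. This difference is independent of the old mean, so it satisfies (2.6) on $J$. Its contribution to the area is $O_q(|J|^{1/2})$, and (2.8) gives (2.13).

For $k=3,4$, repeatedly bisect $J$ as evenly as the grid permits, stopping at single cells. At depth $j$ there are at most $2^j$ nodes, each of length at most $2^{1-j}|J|$. On a cell, $\ell_k=0$. Hence $\ell_k(J)$ is the sum, over the nodes $J'$ with children $J_1',J_2'$, of

$$Z_{J'}=\ell_k(J')-\ell_k(J'_1)-\ell_k(J'_2).$$

This variable is centered, and is a polynomial of weight $k$ in the lower levels of the children. By induction, $\|Z_{J'}\|_2\le C(\Lambda|J'|)^{k/4}$. By Lemma 2.3, the sum at depth $j$ has norm at most $C2^{j/2-jk/4}(\Lambda|J|)^{k/4}$. This is summable in $j$, proving (2.13).

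By hypercontractivity, the homogeneous norm of the increment over $J$ has $L^q$ norm at most $C\sqrt q(\Lambda|J|)^{1/4}$. Rescale $J$ to unit length and apply the Besov–Hölder embedding [8, Corollary A.2] with Hölder exponent $1/p<1/4$. This proves (a).

For (b), use the tree of $I$. Keep the maximal nodes with $V\le1$, and cut each cell with $V>1$ into at most $2V$ equal pieces. Then $\mathcal N\le1+4\sum_j\mathcal N_j$, where $\mathcal N_j$ is the sum of $V(J)\mathbf 1_{V(J)>1}$ over the nodes at depth $j$. Put $a_j=(j+1)(j+2)$. Lemma 2.3, part (a) and Cauchy–Schwarz give

$$\log Ee^{\theta a_j\mathcal N_j}\le2^j\max_JE\big[e^{2\theta a_jV(J)};V(J)>1\big]\le C2^j\exp\big(C\theta^2a_j^22^{-j/2}-c2^{j/2}\big).$$

The right side is summable. Since $\sum_{j\ge0}1/a_j=1$, Hölder's inequality completes the proof. $\square$

**3. Main result.** Let $n$ be large and put $\Lambda=\log n$. Choose

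$$\delta_1\asymp n^{-1/8},\qquad\delta_0\asymp\Lambda^{-5/4},$$

with $\delta_0$ a multiple of $\delta_1$. The corresponding uniform partitions consist of *fine* and *coarse* blocks. Their $\sigma$-fields are $\mathcal G_1\supset\mathcal G_0$.

A *system* is a tensor product

$$Y=\bigotimes_{\nu=1}^NX_{n_\nu}(\cdot,\cdot,x_\nu)$$

of a fixed number of solutions of (1.2), some of which may be complex conjugated. We require that $n_\nu\ge n$, that $\log n_\nu\le C\Lambda$, and that $n_\nu\delta_1$ be an integer. A superscript $(\nu)$ means that a matrix, conjugated if appropriate, acts on the $\nu$th factor.

Fix times $s\le s'\le t$. To prove the flow identity, we allow all the points $x_\nu$ to be translated by a common amount $h$ at time $s'$. For an interval $I$, let $Y(I)$ be the resulting solution over $I\cap[s,t]$. Let $[m]_I$ be the sum of the variations of $m$ at all the points involved.

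We consider only blocks that meet $(s,t)$. Call a block *regular* if it lies in $[s,s']$ or in $[s',t]$. At most three blocks of each size are not regular.

With $K_{\nu\nu'}=K_{n_\nu,n_{\nu'}}(\delta,x_\nu-x_{\nu'})$, define

$$D(\delta)=\sum_\nu\Big(\frac{K_{\nu\nu}}2-\frac{\delta\log n_\nu}{8\pi}\Big)L^{(\nu)}+\sum_{\nu<\nu'}K_{\nu\nu'}\sum_{i<j}B_{ij}^{(\nu)}B_{ij}^{(\nu')}.\tag{3.1}$$

By (2.7), each coefficient in the first sum equals

$$\delta\Big(\frac{\log\delta}{8\pi}+\frac{c_0}2\Big)+O(\delta^{3/4}n^{-1/4}).\tag{3.2}$$

This is the cancellation produced by the counterterm. The next two results also hold if the counterterms are omitted from both (1.2) and (3.1).

LEMMA 3.1. *Let $I$ be a fine or coarse block, of length $\delta$, and let $\mathcal G$ be the corresponding $\sigma$-field.*

*(a) For $I'\subset I$, we have $Y(I')=1+O_q((\delta\Lambda)^{1/4})$ and $\|Y(I')\|\le e^{C([m]_I+\mathcal N)}$. Here $\mathcal N\ge1$ depends only on the bridge, and all its exponential moments are bounded uniformly.*

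*(b) If $I$ is regular, then*

$$E[Y(I)\mid\mathcal G]=1+D(\delta)+\Psi+O_q((\delta\Lambda)^{5/4}),$$

*where $\Psi$ is the sum of the terms of degree at most four in the matrices that involve $m$. For two systems with the same matrices,*

$$\Psi-\Psi'=O_q\big(n^{-1/4}+\max_\nu|x_\nu-x'_\nu|^{1/2}\big).$$

*(c) If $I$ is regular, then almost surely*

$$\|E[Y(I)\mid\mathcal G]-1-D(\delta)\|\le C(\delta\Lambda)^{5/4}+e^{C[m]_I}-1.$$

PROOF. Consider one factor $X$, at a fixed point, with driver $z=m_{n_\nu}+b_{n_\nu}$. Interpolation does not increase variation. On an interval where $V(b_{n_\nu})$ and $[m]$ are at most one, (2.12) bounds the series $\sum_kA\cdot S_k(z)$, which solves the equation without counterterm. Here $A\cdot$ replaces each letter $i$ by $A_i$. The counterterm has variation $O(\delta\Lambda)$, and is included by Duhamel's formula and Gronwall's inequality. Lemma 2.4(b) now gives the exponential bound in (a).

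Put $\varepsilon=V(b_{n_\nu};I)+[m]_I+(\delta\Lambda)^{1/4}$, which is $O_q((\delta\Lambda)^{1/4})$. If $\varepsilon\le1$, the same argument gives $X(I')=1+O(\varepsilon)$ and

$$X(I)=\sum_{k=0}^4A\cdot S_k(z;I)-\frac{\delta\log n_\nu}{8\pi}L+O(\varepsilon^5).$$

If $\varepsilon>1$, these estimates hold with the errors multiplied by the exponential bound. Multiplying the factors proves (a), and expands $Y(I)$ to degree four with remainder $O_q((\delta\Lambda)^{5/4})$.

We first evaluate this expansion with $m$ replaced by zero. A bridge has $\ell_1(I)=0$, and $E\ell_k(I)=0$ by Lemma 2.4. Apart from the identity and the counterterms, only products of two copies of $A\cdot\ell_2$ have nonzero mean. Now

$$A\cdot\ell_2=\sum_{i<j}B_{ij}\int b_{n_\nu}^i\,db_{n_\nu}^j,$$

and areas with different index pairs are uncorrelated. So the expectation is $1+D(\delta)$.

A nonzero term of $\Psi$ contains either no differential of $b$ or exactly two. In the second case, integrate these two differentials first, holding the times of the differentials of $m$ fixed. The result is a product of two increments of the interpolated bridges, unless the differentials are adjacent in the same iterated integral. In that event, the expectation is zero for different components, and half the variance of an increment for equal components.

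Thus each term is multilinear in the paths $m_{n_\nu}(\cdot,x_\nu)$, and at most linear in the bridge covariances. It is bounded in terms of the variation norms of the former and the supremum norms of the latter. The estimate for $\Psi-\Psi'$ now follows from (2.3). This proves (b).

Finally, by Duhamel's formula and (a), replacing $m$ by zero changes $Y(I)$ by at most $C[m]_Ie^{C([m]_I+\mathcal N)}$. Integrate over the bridge and apply (b) with $m=0$ to obtain (c). $\square$

For a coarse block, put $U_I=E[Y(I)\mid\mathcal G_0]$. Independence of the bridges gives the ordered product formula

$$E[Y([s,t])\mid\mathcal G_0]=\prod_IU_I.$$

PROPOSITION 3.2. *Fix a norm on the tensor product space, and let $|\mu|\le C\Lambda$.*

*(a) Let $Q$ be a fixed projection, possibly the identity. If $\|Q(1+D(\delta_0))Q\|\le1+\delta_0\mu$, then*

$$\prod_I\|QU_IQ\|=O_q\big(e^{(t-s)\mu}n^{o(1)}\big).$$

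*The same holds with one factor omitted.*

*(b) Suppose two systems with the same matrices both satisfy the hypothesis of (a) with $Q=1$. If $\max_\nu|x_\nu-x_\nu'|\le\delta_1^3$ and $\|D(\delta_1)-D'(\delta_1)\|\le C\delta_1^{5/4}$, then*

$$E[Y([s,t])-Y'([s,t])\mid\mathcal G_0]=O_q\big(e^{(t-s)\mu}n^{-1/33}\big).$$

PROOF. On a regular coarse block, Lemma 3.1(c) gives

$$\|QU_IQ\|\le\exp\big(\delta_0\mu+C\Lambda^{-5/16}+C[m]_I\big).$$

On the other blocks, Lemma 3.1(a) gives the bound $Ce^{C[m]_I}$. There are $O(\Lambda^{5/4})$ blocks, and $\delta_0^{1/4}\asymp\Lambda^{-5/16}$. By (2.5), the product has $L^q$ norm at most $\exp((t-s)\mu+C_q\Lambda^{15/16})$. This proves (a).

For (b), Lemma 3.1 shows that $E[Y(J)-Y'(J)\mid\mathcal G_1]$ is $O_q((\delta_1\Lambda)^{5/4})$ on a regular fine block $J$. On the other fine blocks, it is $O_q((\delta_1\Lambda)^{1/4})$. For a coarse block $I$, write

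$$Y(I)-Y'(I)=\sum_{J\subset I}Y(I_J^-)\,\big(Y(J)-Y'(J)\big)\,Y'(I_J^+),$$

where $I_J^-$ and $I_J^+$ are the parts of $I$ before and after $J$. The three factors are conditionally independent given $\mathcal G_1$. The outer two are $O_q(1)$, by Lemma 3.1(a) applied to $I$. Hence $U_I-U_I'=O_q(n^{-1/32+o(1)})$.

Now telescope over the coarse blocks. The bounds just used in (a) apply to both systems, so Hölder's inequality gives (b). $\square$

Write $\gamma=(t-s)/T$ and $n_r=(n\wedge r^{-2})\vee1$, and set

$$Z_n(x)=X_n(s,s',x)X_n(s',t,x+h),\qquad G_n(r)=E\operatorname{tr}\big[X_n(0,t,0)X_n(0,t,r)^*\big].$$

By reflection symmetry, $G_n$ is real.

LEMMA 3.3. *Uniformly for bounded $r$,*

$$\|E[Z_n(x)\otimes\overline{Z_n(x+r)}]\|\le n^{o(1)}n_r^{\gamma/2}.\tag{3.3}$$

*If $s=0<t$ and $\rho>0$, then for each $\eta>0$, uniformly in $|r|\le n^{-\eta}$,*

$$G_n(r)=n_r^{\gamma/2+o(1)}.\tag{3.4}$$

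PROOF. For this system, (2.8) and (3.2) give

$$D(\delta_0)=\frac{\delta_0\log n_r}{4\pi}\,\mathcal B+O(\delta_0\log\Lambda).\tag{3.5}$$

For every $\theta>0$ there is a norm in which $\|\mathcal B\|\le\rho+\theta$. So (3.3) follows from Proposition 3.2(a).

We next prove the lower bound in (3.4) for $r=0$, allowing real $n$. Put $\epsilon=\delta_0\Lambda/4\pi\asymp\Lambda^{-1/4}$. With probability tending to one, all coarse blocks satisfy $[m]_I\le\Lambda^{-9/32}$. On this event, $U_I=1+\epsilon\mathcal B+o(\epsilon)$ uniformly over regular blocks. With probability tending to one, the possible last, incomplete block has $\|U_I-1\|\le1/2$.

The operator $\mathcal B$ acts on matrices by $Z\mapsto\sum B_{ij}ZB_{ij}^*$, and so preserves the positive semidefinite cone. Hence $\rho$ is an eigenvalue, and all other eigenvalues have smaller real part. Decompose $v=v_1+v_2$, with $v_1$ in the generalized eigenspace of $\rho$ and $v_2$ in the sum of the others. For each small $\theta>0$, we can choose norms such that, for small $\epsilon$,

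$$|(1+\epsilon\mathcal B)v_1|\ge(1+\epsilon(\rho-\theta))|v_1|,\qquad|(1+\epsilon\mathcal B)v_2|\le(1+\epsilon(\rho-4\theta))|v_2|.$$

Each regular $U_I$ therefore preserves the cone $|v_2|\le|v_1|$, and multiplies $|v_1|$ there by at least $1+\epsilon(\rho-2\theta)$. It follows by Jensen's inequality that

$$G_n(0)\ge cE\Big\|\prod_IU_I\Big\|\ge n^{t\rho/4\pi-o(1)}=n^{\gamma/2-o(1)}.$$

For general $r$, choose a multiple $\delta_1\asymp n_r^{-1/8}$ of $1/n$. Let $n'$ be the largest number at most $ne^{-4\pi\psi(r\sqrt n)}$ for which $n'\delta_1$ is an integer. Then $n'\asymp n_r$. Use $n'$ as the base parameter, and compare the two systems

$$X_n(\cdot,\cdot,0)\otimes\overline{X_n(\cdot,\cdot,r)}\qquad\text{and}\qquad X_{n'}(\cdot,\cdot,0)\otimes\overline{X_{n'}(\cdot,\cdot,0)}.$$

We have $|r|\le n_r^{-1/2}\le\delta_1^3$. By (2.7) and (3.2), their matrices $D(\delta_1)$ differ by $O(\delta_1^{5/4})$. Both obey (3.5). Proposition 3.2(b) gives

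$$G_n(r)=G_{n'}(0)+O(n_r^{\gamma/2-1/34}),$$

which proves (3.4). $\square$

Below, $|\cdot|$ is the Hilbert–Schmidt norm on matrices.

THEOREM 3.4. *Let $A_1,\dots,A_d$ be arbitrary complex matrices, and let $X_n$ be given by (1.2).*

*(i) Let $T'<T$. There is $a>0$ such that, for $0\le t-s\le T'$ and bounded measurable $\varphi$ of compact support, $X_n(s,t,\varphi)$ has a limit satisfying*

$$\|X_n(s,t,\varphi)-X(s,t,\varphi)\|_2\le C\|\varphi\|_\infty n^{-a}.$$

*The constant is uniform for bounded times and supports. Convergence also holds in $L^2(\Omega;H^{-1}_{\rm loc}(\mathbb R))$.*

*(ii) The variable $X(s,t,\varphi)$ is measurable with respect to the time increments of $u$ in $[s,t]\times\operatorname{supp}\varphi$. Let $\chi_\varepsilon$ be a standard mollifier. For smooth $\varphi$ of compact support and $s\le s'\le t$,*

$$X(s,t,\varphi)=\lim_{\varepsilon\to0}\int\varphi(x)\,X(s,s',x)\,\big(\chi_\varepsilon*X(s',t,\cdot)\big)(x)\,dx\qquad\text{in }L^2,$$

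*where the integral denotes the pairing of a distribution with a test function.*

*(iii) If $0<t<T<\infty$, then for real $\varphi$,*

$$E|X(0,t,\varphi)|^2=\iint\varphi(x)\varphi(y)G(x-y)\,dx\,dy,\qquad G(r)=|r|^{-t/T+o(1)}\quad(r\to0).$$

*In particular, $X(0,t,\cdot)$ is nonzero and does not belong to $L^2(\Omega;L^2_{\rm loc})$.*

*(iv) If $t>T$, then for every nonzero real $\varphi\in C_c(\mathbb R)$,*

$$E|X_n(0,t,\varphi)|^2=n^{(t/T-1)/2+o(1)}.$$

PROOF. We prove the estimate in (i) for $Z_n$, uniformly in $|h|\le1$. Let $n'\le n^3$ be a multiple of $n$, let $k\in\{n,n'\}$, and fix a small $\eta\le1/32$.

Suppose $|x-y|\ge n^{-\eta}$. Compare the systems $Z_n(x)\otimes\overline{Z_k(y)}$ and $Z_{n'}(x)\otimes\overline{Z_k(y)}$. By (2.10) and (3.2), both satisfy the hypothesis of Proposition 3.2(a) with $\mu=C(\eta\Lambda+\log\Lambda)$. By (2.9) and (3.2), their matrices $D(\delta_1)$ differ by $O(\delta_1^{5/4})$. For sufficiently small $\eta$, Proposition 3.2(b) yields

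$$\big\|E\big[(Z_n(x)-Z_{n'}(x))\otimes\overline{Z_k(y)}\big]\big\|\le Cn^{-1/40}.\tag{3.6}$$

Divide the line into intervals $\Delta$ of length $n^{-\eta}$, and expand

$$E\Big|\sum_\Delta\int_\Delta\varphi\,(Z_n-Z_{n'})\Big|^2.$$

By (3.6), pairs of intervals that are neither equal nor adjacent contribute at most $C\|\varphi\|_\infty^2n^{-1/40}$. By Cauchy–Schwarz and (3.3), the remaining pairs contribute at most

$$C\sum_\Delta\sum_{k\in\{n,n'\}}E\Big|\int_\Delta\varphi Z_k\Big|^2\le\|\varphi\|_\infty^2\,n^{-\eta(1-\gamma)+o(1)}.$$

Since $\gamma\le T'/T<1$, both bounds are polynomially small. Taking $n'=2n$ proves convergence along powers of two. For general $n$, choose $2^j\in[n,2n)$, and compare both $n$ and $2^j$ with $n2^j$. This proves the stated rate. Applying it to localized Fourier modes gives convergence in $H^{-1}_{\rm loc}$, and completes (i).

The convergence is locally uniform in $(s,t)$, so the limit is continuous in these variables with values in $L^2$. When $n>1/\varepsilon$, the variable $X_n(s+\varepsilon,t-\varepsilon,\varphi)$ has the measurability asserted in (ii). Let $n\to\infty$ and then $\varepsilon\to0$.

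For fixed $n$, the variable $\int\varphi Z_n$ is $L^2$-continuous in $h$, and equals $X_n(s,t,\varphi)$ at $h=0$. Uniform convergence passes both properties to the limit. Averaging this limit against $\chi_\varepsilon(-h)\,dh$ gives the pairing in (ii), by convergence in $H^{-1}_{\rm loc}$. This proves the flow identity.

For (iii), the same telescoping applied to (3.6) shows that $G_n(r)$ has a limit $G(r)$ for $r\ne0$. Moreover,

$$|G_n(r)-G(r)|\le Cn^{-1/40}\qquad(n^{-\eta}\le|r|\le C).$$

Taking $n=\lceil|r|^{-1/\eta}\rceil$ in (3.4) gives the asymptotics of $G$. By (3.3), the region $|x-y|<n^{-\eta}$ makes a vanishing contribution to $E|X_n(0,t,\varphi)|^2$, which proves the integral formula. This formula shows that $E|(\chi_\varepsilon*X)(x)|^2$ is independent of $x$ and tends to infinity. The last assertion of (iii) follows.

Finally, let $\gamma=t/T>1$. We have

$$E|X_n(0,t,\varphi)|^2=\int G_n(r)\int\varphi(x)\varphi(x+r)\,dx\,dr.$$

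The inner integral is bounded below by a positive constant near $r=0$. By (3.4), the region $|r|\le n^{-\eta}$ contributes $n^{(\gamma-1)/2+o(1)}$. By (3.3), the rest contributes at most $n^{\eta\gamma+o(1)}$. Choosing $\eta$ small proves (iv). $\square$

**4. Examples.**

4.1. *Iterated integrals.* Let $S_n^w(s,t,x)$ be the coefficient of the word $w$ in the solution of (1.2), with the $A_i$ treated as noncommuting indeterminates. For $|w|\le3$, this is the ordinary iterated integral of $u_n$. Write $A_w$ for the product of matrices corresponding to $w$.

PROPOSITION 4.1. *For every word $w$ and all $s\le t$, the limit $S^w(s,t,\varphi)=\lim_nS_n^w(s,t,\varphi)$ exists in $L^2$. For any matrices and $t-s<T$,*

$$X(s,t,\varphi)=\sum_{k\ge0}\sum_{|w|=k}S^w(s,t,\varphi)A_w,$$

*and the series in $k$ converges geometrically in $L^2$.*

PROOF. Let the $A_i$ be multiplication by the generators in a truncated tensor algebra. Then $\mathcal B$ is nilpotent, so $T=\infty$, and Theorem 3.4 gives the first claim.

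For general matrices, replacing $A$ by $zA$ multiplies $L$ by $z^4$ and $\mathcal B$ by $|z|^4$. Choose $R>1$ with $R^4(t-s)<T$. The constants in Section 3 depend only on bounds for the matrices and on the norm chosen for $\mathcal B$. Convergence is therefore uniform on $|z|=R$. Each approximation is entire in $z$, so Cauchy's estimates finish the proof. $\square$

4.2. *Rotations.* Assume that the $A_i$ are real and skew-symmetric, that $L=-\kappa1$ with $\kappa>0$, and that only scalar matrices commute with all the $B_{ij}$. These assumptions hold for every nontrivial, absolutely irreducible orthogonal representation of a compact semisimple Lie algebra, with a basis orthonormal for minus the Killing form.

The map $\mathcal B$ sends the identity matrix to $\kappa$ times itself. By positivity, $\rho=\kappa$. Let $g_n(t,x)$ be the orthogonal matrix solving (1.2) from time zero without the counterterm. Then

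$$X_n(0,t,x)=n^{\gamma/4}g_n(t,x),\qquad\gamma=\frac{t\kappa}{2\pi}.$$

For the standard generators of $SO(3)$, we have $\kappa=2$ and $T=\pi$.

PROPOSITION 4.2. *(a) If $t<T$, then $n^{\gamma/4}g_n(t,\varphi)\to X(0,t,\varphi)$ in $L^q$ for every finite $q$.*

*(b) If $t>T$, then for real $\varphi_1,\dots,\varphi_k\in C_c(\mathbb R)$,*

$$\big(u,\ (n^{1/4}g_n(t,\varphi_j))_{j\le k}\big)\Rightarrow\big(u,\ (\sigma_t\mathcal W(\varphi_j))_{j\le k}\big),\qquad\sigma_t^2=\frac1M\int_{\mathbb R}e^{-t\kappa\psi(y)}\,dy.$$

*Here $\mathcal W$ is an $M\times M$ matrix of independent standard white noises on $\mathbb R$, independent of $u$.*

PROOF. Consider the system $Y=\bigotimes_{\nu=1}^Ng_n(\cdot,x_\nu)$. At scale $y$, form clusters by joining points at distance at most $y$. Two points first belong to the same cluster at a scale between $|x_\nu-x_{\nu'}|/N$ and $|x_\nu-x_{\nu'}|$. Therefore (2.8) gives

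$$D(\delta_0)=\frac{\delta_0}{4\pi}\int_{n^{-1/2}}^1\ \sum_{\text{clusters }\mathcal C}\ \sum_{i<j}\Big(\sum_{\nu\in\mathcal C}B_{ij}^{(\nu)}\Big)^2\,\frac{dy}y+O(\delta_0\log\Lambda).\tag{4.1}$$

The matrix $D(\delta_0)$ is symmetric. Every square in (4.1) is negative semidefinite, and a singleton cluster contributes $-\kappa$. Let $d_\nu$ be the distance from $x_\nu$ to its nearest neighbor, with $d_1=1$ if $N=1$. Proposition 3.2(a) yields

$$\|E[Y([0,t])\mid\mathcal G_0]\|_1\le n^{o(1)}\prod_\nu(1+\sqrt n\,d_\nu)^{-\gamma/2}.\tag{4.2}$$

To integrate this bound, fix the graph that sends each point to its nearest neighbor. Outside a null set, each component has one cycle, of length two. Use as coordinates one position per component and the displacements along the edges. A cycle then carries the weight $(1+\sqrt n|r|)^{-\gamma}$. Every other edge carries the weight $(1+\sqrt n|r|)^{-\gamma/2}$.

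If $\gamma<1$, the integral of (4.2) over a bounded set is at most $n^{-N\gamma/4+o(1)}$. Thus every moment of $X_n(0,t,\varphi)$ is at most $n^{o(1)}$. Interpolating with the $L^2$ rate in Theorem 3.4, and telescoping as in its proof, gives (a).

Now let $\gamma>1$. A cycle integrates to $O(n^{-1/2})$. Every other edge integrates to $O(n^{-\gamma'/4})$, where $\gamma'=\gamma\wedge\frac32>1$. Fix a small $\eta\le1/32$. Call a configuration *paired* if its points form pairs of diameter at most $n^{-1/2+\eta}$, with different pairs at distance at least $n^{-\eta}$.

After multiplication by $n^{N/4}$, the integral of (4.2) over all other configurations tends to zero. Indeed, an edge outside a cycle gains a factor $n^{-(\gamma'-1)/4}$. A long cycle gains $n^{-\eta(\gamma-1)}$, and two nearby pairs gain $n^{-\eta}$. This also disposes of odd $N$.

Consider a paired configuration, with displacements $r_1,\dots,r_{N/2}$. Put $\omega=\kappa\sum_j\psi(r_j\sqrt n)$. On each pair of tensor factors, take the unit vector corresponding to the matrix $1/\sqrt M$, and let $w$ be the tensor product of these vectors. Let $P=ww^{\mathsf T}$ and $Q=1-P$. We claim that

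$$E[Y([0,t])\mid\mathcal G_0]=e^{-t\omega}P+O_q(n^{-a}),\tag{4.3}$$

where $a>0$ does not depend on $\eta$.

By (2.7) and (2.9),

$$D(\delta_1)w=-\delta_1\omega w+O(\delta_1^{5/4}).$$

Compare $Y$ with the system in which the two points of each pair coincide. That system fixes $w$ identically, for every multiple of $A$ and of $m$. Its term $\Psi$ therefore annihilates $w$. Lemma 3.1(b) now gives, on each regular fine block,

$$E[Y(J)\mid\mathcal G_1]\,w=e^{-\delta_1\omega}w+O_q((\delta_1\Lambda)^{5/4}).$$

The same holds for multiplication by $w^{\mathsf T}$ on the left. All these conditional expectations are contractions. Telescoping over the fine blocks, with Lemma 3.1(a) for the last one, gives

$$U_I=e^{-|I\cap[0,t]|\omega}P+QU_IQ+O_q(n^{-1/33}).$$

Multiplying over the coarse blocks, we obtain

$$\prod_IU_I=e^{-t\omega}P+\prod_IQU_IQ+O_q(n^{-1/34}).$$

For $n^{-1/2+\eta}<y<n^{-\eta}$, the clusters in (4.1) are exactly the pairs. On a pair, $B_{ij}\otimes1+1\otimes B_{ij}$ acts by $Z\mapsto[B_{ij},Z]$. By assumption, the common kernel of these operators over all pairs is spanned by $w$. Hence $\|Q(1+D(\delta_0))Q\|\le1-c\delta_0\Lambda$, with $c>0$ independent of $\eta$. Proposition 3.2(a) shows that $\prod_IQU_IQ=O_q(n^{-ct+o(1)})$. This proves (4.3).

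The paired configurations have volume $O(n^{-N/4+N\eta/2})$. Choosing $\eta<a/N$ makes the integrated error in (4.3) negligible after multiplication by $n^{N/4}$. In the main term, substitute $y_j=r_j\sqrt n$. Since $e^{-t\kappa\psi(y)}\asymp(1+|y|)^{-\gamma}$ is integrable, a pair of entries $(i,j)$ and $(i',j')$, tested against $\varphi$ and $\varphi'$, contributes in the limit

$$\sigma_t^2\,\mathbf 1_{i=i'}\mathbf 1_{j=j'}\int\varphi\varphi'.$$

Summing over pairings gives Wick's formula. Thus every joint moment of the variables $n^{1/4}g_n(t,\varphi_j)$, conditioned on $\mathcal G_0$, converges in $L^1$ to the corresponding moment of the variables $\sigma_t\mathcal W(\varphi_j)$.

Finally, let $H\ge0$ be a bounded Lipschitz function of finitely many values of $u$. Rounding their times to the coarse grid approximates $H$ in $L^2$ by $\mathcal G_0$-measurable variables. Since all moments are bounded, the joint moments weighted by $H$ converge to $EH$ times the Gaussian moments. The Gaussian law is determined by its moments, so (b) follows. $\square$
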